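\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\upshape(\roman*)}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{claim}[teo]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}

\title[Rigidity of $uu$-states]{Rigidity of $uu$-states in arbitrary dimension and finite regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a $C^r$ partially hyperbolic diffeomorphism with one-dimensional center. We show that an ergodic $uu$-state with positive center exponent is either physical or jointly integrable up to order $r$. The dimension is arbitrary, $r$ is any number in $(1,\infty]$, and no bunching is assumed. This extends, in its measurable form, the dichotomy of Eskin, Potrie and Zhang for $C^\infty$ diffeomorphisms of $3$-manifolds. The proof is direct and does not go through quantitative non-integrability.
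\end{abstract}

\maketitle

\section{Introduction}

Consider a $C^r$ diffeomorphism $f$, with $1<r\le\infty$, of a closed manifold $M$ of any dimension. We suppose that $f$ is partially hyperbolic with one-dimensional center. That is, there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nontrivial bundles with $\dim E^c=1$, a Riemannian metric and $\lambda<1$ such that, writing $\lambda^c(x)=\|Df|_{E^c(x)}\|$,
\[
\|Df|_{E^s(x)}\|<\lambda\min\{1,\lambda^c(x)\},\qquad
\|(Df|_{E^u(x)})^{-1}\|<\lambda\min\{1,\lambda^c(x)^{-1}\}.
\]
Let $\cW^s,\cW^u$ be the strong foliations and $W^s_R(x),W^u_R(x)$ the balls of radius $R$ in their leaves. The metric is scaled so that unit balls are almost flat. Following \cite{EPZ} we set
\[
W^{s,n}_R(x)=f^n(W^s_R(f^{-n}x)),\qquad W^{u,n}_R(x)=f^{-n}(W^u_R(f^nx)).
\]

A \emph{$uu$-state} is an invariant probability measure whose conditional measures along $\cW^u$ are absolutely continuous. An ergodic $uu$-state with negative center exponent is physical: its basin has positive volume. This can fail when the exponent is positive, because the measure may sit on a repelling hypersurface tangent to $E^s\oplus E^u$. We show that a failure always forces stable--unstable quadrilaterals to close up, to an order equal to the regularity of $f$.

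For nearby points $y,z$ define the \emph{gap}
\[
\Delta(y,z)=d\big(W^u_1(y),W^s_1(z)\big).
\]
Let $\mu$ be an ergodic measure and $\mu^s_x$ its leafwise measure on $\cW^s(x)$. Denote by $-\chi^s$ its largest exponent in $E^s$, by $\chi^c$ its center exponent, and by $\chi^u$ its smallest exponent in $E^u$. Put $\ell(t)=\lceil t/\chi^s\rceil$ and $m(t)=\lceil t/\chi^u\rceil$. For typical $x$, both factors of
\[
\square_t(x)=\big(\supp\mu^s_x\cap W^{s,\ell(t)}_1(x)\big)\times W^{u,m(t)}_1(x)
\]
have diameter at most $e^{-t+o(t)}$.

\begin{defi}\label{def.JI}
A $uu$-state $\mu$ is \emph{jointly integrable up to order $r<\infty$} if for $\mu$-almost every $x$
\[
\sup_{(y,z)\in\square_t(x)}\Delta(y,z)\le e^{-rt+o(t)}\qquad\text{as }t\to\infty.
\]
It is jointly integrable up to order $\infty$ if this holds for every finite $r$.
\end{defi}

The measures $\mu^s_x$ have no atoms, since $uu$-states have positive entropy. So the definition does concern nontrivial quadrilaterals. Our main result is the following.

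\begin{teo}\label{teo.main}
Let $1<r\le\infty$ and let $f$ be a $C^r$ partially hyperbolic diffeomorphism with one-dimensional center of a closed manifold. Let $\mu$ be an ergodic $uu$-state with positive center exponent. Then either $\mu$ is SRB, and hence physical, or $\mu$ is jointly integrable up to order $r$.
\end{teo}

The second alternative can be read as a tangency at a fixed stable distance.

\begin{cor}\label{cor.main}
Let $f,\mu$ be as in Theorem \ref{teo.main}, with $\mu$ not SRB. There is $\rho>0$ such that, for $\mu$-almost every $x$, the following hold uniformly in $y\in\supp\mu^s_x\cap W^s_\rho(x)$ and $z\in W^u_\rho(x)$.
\begin{enumerate}
\item If $r=\infty$, then $\Delta(y,z)=O\big((d(x,y)\,d(x,z))^\tau\big)$ for every $\tau>0$.
\item If $\dim M=3$ and $2\le r<\infty$, then $\Delta(y,z)=O(d(x,z)^\tau)$ for every $\tau<\frac{r\chi^s+\chi^c}{\chi^s+\chi^u}$. This bound on $\tau$ is larger than $r/2$.
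\end{enumerate}
The implied constants depend on $x$ and $\tau$.
\end{cor}

The closest earlier result is that of Eskin, Potrie and Zhang \cite[Theorem 1.2 and Corollary 2.28]{EPZ}, for $\dim M=3$ and $r=\infty$. They analyse the failure of the quantitative non-integrability condition (QNI) of Katz \cite{Katz}, and then apply his theorem that QNI implies the SRB property. They raise the question of higher dimensions. They also note that their arguments need a very high regularity, which depends on the measure and which they do not estimate. Theorem \ref{teo.main} removes both restrictions. Corollary \ref{cor.main}(i) is incompatible with QNI, so it also recovers the case of Katz's theorem used in \cite{EPZ}.

Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFRH} derive extra invariance from QNI in any dimension, in class $C^\infty$, and the smooth case of our theorem overlaps with their work. In class $C^2$, Alvarez, Leguil, Obata and Santiago \cite{ALOS} treat fully supported $uu$-states of Anosov diffeomorphisms of $\mathbb T^3$ with $C^1$ stable holonomies. Their key alternative is the vanishing of an angle between strong unstable directions. Corollary \ref{cor.main}(ii) gives this first order tangency for every $C^2$ partially hyperbolic diffeomorphism in dimension three, with no condition on the holonomies.

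Our conclusion, like that of \cite[Corollary 2.28]{EPZ}, concerns the conditional measures and has measurable constants. In dimension three, \cite[\S 8]{EPZ} goes on to pass from the failure of QNI to all points of $\supp\mu$. We neither use nor extend that passage. Nor do we prove exact joint integrability. For that question in dimension three see \cite{LXZ}, which treats conservative maps and reports on forthcoming work for Anosov maps.

The proof uses the exponential drift of Benoist--Quint \cite{BQ} and Eskin--Mirzakhani \cite{EM}, as adapted to diffeomorphisms in \cite{BRH,Katz,ALOS}. Approximating the gap by a finite-dimensional object is the factorization idea of \cite{EM,Katz,BEFRH}. Our contribution is an approximation which loses no regularity (\S\ref{s.approx}), by spaces of functions for which a soft non-concentration estimate holds (\S\ref{s.spread}). Together these replace the QNI hypothesis and the templates of \cite{EPZ}. A covering argument (\S\ref{s.drift}) replaces regularity of the holonomies.

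\section{Context and main technical result}\label{s.context}

From now on $\mu$ is an ergodic $uu$-state with $\chi^c>0$. Joint integrability up to every order less than $r$ implies it up to order $r$. We may therefore assume that $r$ is finite and not an integer, and we put $k=\lfloor r\rfloor$.

\subsection{Conventions}
We write $x_n=f^n(x)$ and $S_n(x)=\log\|Df^n|_{E^c(x)}\|$. Constants in $O(\cdot)$ and $\asymp$, and constants denoted $C$, depend only on $f,\mu,r$ unless stated otherwise. Terms $o(\cdot)$ may depend on the typical point $x$. A positive measurable function $F$ is \emph{$\eps$-tempered} if $F(x_n)\le e^{\eps|n|}F(x)$ for all $n\in\mathbb Z$.

Definition \ref{def.JI} does not depend on the metric. We take a smooth adapted metric for which the three bundles are almost orthogonal, and multiply it by a large constant. We can then assume that, up to scale $100(\|Df\|+\|Df^{-1}\|)$, exponential charts are almost isometric and discs in strong leaves are graphs of slope less than $1/100$.

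The local strong manifolds are uniformly $C^r$. They and the three bundles depend H\"older continuously on the point \cite{HPS,PSW}. By interpolation, so do the $k$-jets of the leaves. Fix a common H\"older exponent $\theta\in(0,r-k)$. We use the resulting bounded distortion estimates for $\lambda^c$ and for $J^u=|\det Df|_{E^u}|$ freely.

By Pesin theory \cite{BP}, for every $\eps>0$ there is an $\eps$-tempered function $C_\eps$ such that
\begin{equation}\label{eq.pesin}
d(x_n,y_n)\le C_\eps(x)e^{-(\chi^s-\eps)n}\qquad(y\in W^s_2(x),\ n\ge0).
\end{equation}
Indeed, $W^s_2(x)$ enters a Pesin chart after a number of steps logarithmic in the size of the chart at $x$. The same holds for $f^{-1}$, $W^u_2(x)$ and $\chi^u$.

\subsection{Conditional measures}
The conditional measures of $\mu$ on strong unstable plaques have densities proportional to
\begin{equation}\label{eq.density}
\varrho_x(x')=\prod_{n\ge1}\frac{J^u(x_{-n})}{J^u(x'_{-n})}
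\end{equation}
with respect to leaf volume \cite[Chapter 11]{BDV}. On plaques of bounded size they are bounded above and below.

Fix a measurable partition $\xi$ subordinate to $\cW^s$, as in \cite{LS}. Thus $f\xi$ refines $\xi$, and almost every atom $\xi(x)$ lies in $W^s_{1/2}(x)$ and contains a neighborhood of $x$ in its leaf. Put $\xi_\ell(x)=f^\ell(\xi(x_{-\ell}))\subset W^{s,\ell}_1(x)$. Let $\mu^s_{x,\ell}$ be the conditional measure on $\xi_\ell(x)$, which is the normalized restriction of $\mu^s_x$.

\subsection{The gap in a chart}\label{ss.gap}
Use $\exp_p$ to get coordinates $(a,b,c)\in E^u(p)\times E^s(p)\times E^c(p)$. Let $U=(U^b,U^c)$ be a function of $a$, and $V=(V^a,V^c)$ a function of $b$. Suppose that $|U(0)|,|V(0)|\le\sigma$ and that both are $\frac1{10}$-Lipschitz on the ball of radius $2\sigma$. That ball contains a unique solution of $b^*=U^b(a^*)$, $a^*=V^a(b^*)$. Set
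\[
g(U,V)=U^c(a^*)-V^c(b^*).
\]
The following facts are immediate from the smallness of the slopes.
\begin{enumerate}[label={\upshape(G\arabic*)}]
\item $g$ is Lipschitz in $(U,V)$ for the sup norm on the ball of radius $2\sigma$.
\item Let $y,z$ be close to $p$, and let $W^u_1(y)$ and $W^s_1(z)$ be the graphs of $U_y$ and $V_z$. Then $\Delta(y,z)\asymp|g(U_y,V_z)|$.
\item If $\eta=\exp_y^{-1}z$ is small and $|\eta^s|+|\eta^u|\le2|\eta^c|$, then $\Delta(y,z)\asymp\Delta(z,y)\asymp d(y,z)$.
\end{enumerate}

\subsection{Main technical statement}
Fix $\gamma>0$ and let $I_t=\{\ell(t),\dots,\ell((1+\gamma)t)\}$. For $R\in\{1,2\}$, let $\PP^R_t$ be the law of $(\ell,x,y,z)$ chosen as follows. First, $\ell$ is uniform in $I_t$ and $x$ is independent of it with law $\mu$. Given these, $y$ and $z$ are independent: $y$ has law $\mu^s_{x,\ell}$, and $z$ is distributed by normalized volume on $W^{u,m(t)}_R(x)$.

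The law of $(\ell,x,y)$ is symmetric in $x$ and $y$. The law of $z$ is at most $C\mu$. To see this, apply $f^{m(t)}$ and use bounded distortion together with the bounds on \eqref{eq.density} in finitely many foliated boxes.

\begin{teo}\label{teo.tech}
If $\mu$ is not SRB, then for every $0<A<r$ and every $\gamma>0$,
\[
\lim_{t\to\infty}\PP^1_t\big(\Delta(y,z)\ge e^{-At}\big)=0.
\]
\end{teo}

This is proved in \S\ref{s.drift}. Theorem \ref{teo.main} is deduced from it in \S\ref{s.pointwise}.

\section{Transverse measures}\label{s.transverse}

Let $\cW^{cu}(x)$ be the Pesin unstable manifold of a typical point $x$. It consists of the points whose backward orbits approach that of $x$ exponentially fast. It is tangent to $E^c\oplus E^u$ and foliated by strong unstable leaves. The measure $\mu$ is \emph{SRB} if its leafwise measures $\mu^{cu}_x$ on these manifolds are absolutely continuous. Being ergodic and hyperbolic, it is then physical \cite{BP}.

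The construction below is standard; compare \cite{LY,Katz,ALOS}. We include it because of the low regularity.

\begin{prop}\label{p.transverse}
There is an invariant set $\Omega$ of full measure, and for $x\in\Omega$ there are a map $\pi_x:\cW^{cu}(x)\to E^c(x)$ and a nonzero Radon measure $\nu_x$ on $E^c(x)$, depending measurably on $x$, with the following properties.
\begin{enumerate}
\item $\pi_x$ is a surjective $C^1$ submersion, $\pi_x(x)=0$, and its fibers are the strong unstable leaves.
\item $\nu_{f(x)}\propto(Df)_*\nu_x$.
\item If $x'\in\Omega\cap\cW^{cu}(x)$, then $\nu_x\propto\psi_*\nu_{x'}$, where $\psi(\omega)=\pi_x(x')+h_{x',x}\omega$ and $h_{x',x}:E^c(x')\to E^c(x)$ is linear and invertible. If $x'\in W^u_2(x)$, then $\|h_{x',x}\|\asymp1$.
\item If $\nu_x$ is absolutely continuous for almost every $x$, then $\mu$ is SRB.
\end{enumerate}
\end{prop}

\begin{proof}
For $x'\in\cW^{cu}(x)$ put $\eta_n=\exp_{x_{-n}}^{-1}(x'_{-n})$. Locally uniformly in $x'$ we have $|\eta_n|\le e^{-n\chi^c+o(n)}$, and $\eta_n=Df\,\eta_{n+1}+O(|\eta_{n+1}|^{1+\theta})$. Hence the limit
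\[
\pi_x(x')=\lim_n Df^n(\eta_n^c)
\]
exists locally uniformly, and $\pi_{f(x)}\circ f=Df\circ\pi_x$.

By domination and H\"older continuity of the splitting, the derivatives also converge locally uniformly. The limit vanishes on $E^u(x')$. On $E^c(x')$ it is a linear map $h_{x',x}$ of norm $\prod_{n\ge1}\lambda^c(x_{-n})/\lambda^c(x'_{-n})$, and $h_{x'',x}=h_{x',x}h_{x'',x'}$. So $\pi_x$ is a $C^1$ submersion which is constant on strong unstable leaves. Comparing derivatives gives
\begin{equation}\label{eq.affine}
\pi_x=\pi_x(x')+h_{x',x}\circ\pi_{x'}.
\end{equation}

Take arbitrarily large $n$ with $x_{-n}$ in a fixed Pesin set. The local unstable manifold of $x_{-n}$ contains a curve of fixed length through $x_{-n}$, transverse to $E^u$. Along this curve $\pi_{x_{-n}}$ is strictly monotone and covers an interval of fixed size around $0$. Applying $f^n$ shows that $\pi_x$ is onto. For any two points of $\cW^{cu}(x)$ and $n$ large, the strong unstable plaques of their $n$-th preimages cross this curve. If the two points have the same image under $\pi_x$, the crossing points coincide. This proves (i).

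The product \eqref{eq.density} converges locally uniformly on $\cW^{cu}(x)$. Let $m_{x,\omega}$ be the measure $\varrho_x\vol$ on the leaf $\pi_x^{-1}(\omega)$. In each foliated box of $\cW^{cu}(x)$, the conditional measures of $\mu^{cu}_x$ on plaques are proportional to the $m_{x,\omega}$. Since the fibers are connected, the transverse measures of these boxes glue to a unique Radon measure $\nu_x$ with
\[
\mu^{cu}_x=\int m_{x,\omega}\,d\nu_x(\omega).
\]
The point $0$ lies in its support. We normalize $\nu_x$ by requiring a fixed continuous bump function of $|\omega|$ to have integral $1$.

Changing the base point multiplies $\varrho_x$ by a constant, and $f_*m_{x,\omega}=J^u(x)^{-1}m_{f(x),Df\omega}$. Thus (ii) and (iii) follow from \eqref{eq.affine} and the corresponding properties of leafwise measures. Item (iv) follows from Fubini's theorem.
\end{proof}

The next lemma is the usual end of a drift argument; compare \cite{BRH}.

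\begin{lemma}\label{l.affine}
Suppose that $\mu$ is not SRB. For almost every $x$, each affine bijection $\psi$ of $E^c(x)$ with $\psi_*\nu_x\propto\nu_x$ fixes $0$.
\end{lemma}

\begin{proof}
These maps form a closed group $G(x)$, and $Df$ conjugates $G(x)$ to $G(f(x))$. By ergodicity, its subgroup of translations is almost surely of one type: full, infinite cyclic or trivial. In the first case $\nu_x$ is quasi-invariant under all translations, hence absolutely continuous, and $\mu$ is SRB.

Since $\chi^c>0$, Poincar\'e recurrence shows that a measurable function $F\ge0$ with $F\circ f=\lambda^cF$ vanishes almost everywhere. Applied to the length of a generator, this excludes the second case. In the third case $G(x)$ is abelian. If it is nontrivial, it has a unique common fixed point $p(x)$, and taking $F=|p|$ gives $p(x)=0$.
\end{proof}

\section{Finite-dimensional approximation of the gap}\label{s.approx}

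\subsection{Spaces of functions on the leaves}
For $0\le j\le k$, let $J_j(y)$ be the $j$-jet at $y$ of the submanifold $\cW^u(y)$; in particular $J_0(y)=y$. We embed the manifold of $j$-jets of submanifolds smoothly in a Euclidean space, in such a way that the first coordinates give a fixed embedding of the base point. Then $J=(J_0,\dots,J_k)$ is a $\theta$-H\"older map from $M$ to a Euclidean space.

Fix an integer $\mathsf d\ge r/\theta$. Let $\cP\subset C^0(M)$ be the space of polynomials of degree at most $\mathsf d^2$ in the coordinates of $J$.

\begin{defi}
Let $\cV^s(x)$ be the space of functions on $\cW^s(x)$ which are limits, uniformly on compact subsets of the leaf, of sequences $P_n\circ f^n$ with $P_n\in\cP$. The space $\cV^u(x)$ of functions on $\cW^u(x)$ is defined in the same way from $f^{-1}$ and the jets $J'$ of stable leaves.
\end{defi}

The space $\cV^s(x)$ contains the constants and depends only on the leaf. Composition with $f$ maps $\cV^s(f(x))$ bijectively onto $\cV^s(x)$.

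Moreover $\dim\cV^s(x)\le\dim\cP$. Indeed, if $\phi_1,\dots,\phi_q$ are linearly independent, there are points with $\det(\phi_i(y^j))\ne0$. The approximating elements of $\cP$ are then independent for large $n$.

Membership in $\cV^s(x)$ says that the distance to $\cP\circ f^n$ tends to zero on each compact set. After parametrizing the leaves measurably, this is a Borel condition. By measurable selection, $\cV^s(x)$ has a basis depending measurably on $x$. The same remarks apply to $\cV^u(x)$.

Write $g_x(y,z)=g(U_y,V_z)$, computed in the chart centered at $x$.

\begin{prop}\label{p.approx}
For almost every $x$ there is $B_x\in\cV^s(x)\otimes\cV^u(x)$, depending measurably on $x$, such that
\[
|g_x(y,z)-B_x(y,z)|\le e^{-rt+o(t)}
\]
uniformly in $y\in W^{s,\ell(t)}_2(x)$ and $z\in W^{u,m(t)}_2(x)$.
\end{prop}

\subsection{Linearization}
The following lemma is a Lyapunov--Perron argument. It plays the role that non-stationary normal forms \cite{KS} have in \cite{EPZ,BEFRH}.

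\begin{lemma}\label{l.linear}
Let $\Phi:M\to\RR^N$ be continuous, let $x\mapsto L_x$ be a bounded measurable family of $N\times N$ matrices, and let $\alpha>0$. Assume that
\[
|\Phi(f(y))-L_x\Phi(y)|\le Cd(x,y)^\alpha\qquad(y\in W^s_2(x)).
\]
Then for almost every $x$ there are matrices $M_{x,n}$ such that $M_{x,n}\Phi\circ f^n$ converges locally uniformly on $\cW^s(x)$ to a map $\widetilde\Phi_x$, and
\[
\sup_{W^{s,\ell}_2(x)}|\Phi-\widetilde\Phi_x|\le e^{-\alpha\chi^s\ell+o(\ell)}.
\]
\end{lemma}

\begin{proof}
Put $\beta=\alpha\chi^s$ and let $\Pi_x$, $\mathcal S_x$, $\kappa$ be given by Theorem \ref{teo.oseledets}. Set
\[
M_{x,n}=(L^n_x|_{\mathcal S_x})^{-1}\Pi_{x_n},\qquad e_i=\Phi(y_{i+1})-L_{x_i}\Phi(y_i).
\]
Fix $0<\eps<\kappa$. Below, $C'$ denotes constants depending on $x$ and $\eps$. By \eqref{eq.pesin} at $x_{-\ell}$, for $y\in W^{s,\ell}_2(x)$ and $i\ge-\ell$ we have
\[
|e_i|\le C'e^{\eps\ell}e^{-(\beta-\eps)(\ell+i)}.
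\]
Now $M_{x,n+1}\Phi(y_{n+1})-M_{x,n}\Phi(y_n)=M_{x,n+1}e_n$, and $\|M_{x,n}\|\le C'e^{(\beta-\kappa)n}$. So the limit $\widetilde\Phi_x(y)$ exists and
\[
|\widetilde\Phi_x(y)-\Pi_x\Phi(y)|\le C'e^{-(\beta-2\eps)\ell}.
\]
Every compact subset of the leaf eventually enters $W^s_2(x_n)$, so the convergence is locally uniform on the whole leaf.

For the other component we use the past:
\[
(1-\Pi_x)\Phi(y)=L^\ell_{x_{-\ell}}(1-\Pi_{x_{-\ell}})\Phi(y_{-\ell})+\sum_{i=1}^{\ell}L^{i-1}_{x_{1-i}}(1-\Pi_{x_{1-i}})e_{-i}.
\]
Each of the $\ell+1$ terms is at most $C'e^{-(\beta-3\eps)\ell}$. Since $\widetilde\Phi_x$ does not depend on $\eps$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{p.approx}}
Fix $j\le k$. The action of jets of diffeomorphisms on jets of submanifolds is smooth. Hence
\[
J_j(f(y))=F_j\big(\mathrm{jet}^j f(y),J_j(y)\big)
\]
for a $C^\infty$ map $F_j$, which we extend to the ambient Euclidean space. The map $y\mapsto\mathrm{jet}^jf(y)$ is $C^{r-j}$. Up to an error $O(d(x,y)^{r-j})$, it equals its Taylor polynomial at $x$ in the ambient coordinates of $y$. These are among the coordinates of $J_j(y)$.

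Let $\Phi_j$ be the vector of all monomials of degree at most $\mathsf d$ in $J_j$. We have shown that $\Phi_j(f(y))$ is a uniformly smooth function of $J_j(y)$, up to $O(d(x,y)^{r-j})$. Expand this function to degree $\mathsf d$ at $J_j(x)$. The remainder is $O(d(x,y)^{\theta\mathsf d})=O(d(x,y)^r)$. So $\Phi_j$ satisfies the hypothesis of Lemma \ref{l.linear} with $\alpha=r-j$.

Keeping the coordinates of degree one, we get maps $\widetilde J_j$ on $\cW^s(x)$ with
\begin{equation}\label{eq.jets}
|J_j-\widetilde J_j|\le e^{-(r-j)t+o(t)}\quad\text{on }W^{s,\ell(t)}_2(x).
\end{equation}
By construction, every polynomial of degree at most $\mathsf d$ in $\widetilde J=(\widetilde J_0,\dots,\widetilde J_k)$ lies in $\cV^s(x)$. The same argument for $f^{-1}$ gives maps $\widetilde J'$ on $\cW^u(x)$.

Let $y,z$ be as in the proposition. They lie within $\sigma=e^{-t+o(t)}$ of $x$. On a ball of radius $C\sigma$, the function $U_y$ is within $O(\sigma^r)$ of its Taylor polynomial of degree $k$ at the point $a(y)$. The center $a(y)$ is a smooth function of $J_0(y)$, and the coefficient of order $j$ is a smooth function of $J_j(y)$. Extend these functions to the ambient spaces and replace each $J_j(y)$ by $\widetilde J_j(y)$. By \eqref{eq.jets}, the polynomial changes on that ball by at most
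\[
C\sum_{j\le k}\sigma^je^{-(r-j)t+o(t)}\le e^{-rt+o(t)},
\]
and its slope there remains small. Do the same for $V_z$.

By the implicit function theorem, $g$ is a smooth function of the coefficients of two such polynomials. So (G1) gives
\[
|g_x(y,z)-\Psi_x(\widetilde J(y),\widetilde J'(z))|\le e^{-rt+o(t)},
\]
where $\Psi_x$ is $C^\infty$ near $(J(x),J'(x))$ and does not depend on $t$. The arguments of $\Psi_x$ are within $e^{-\theta t+o(t)}$ of this point. Replacing $\Psi_x$ by its Taylor polynomial of degree $\mathsf d$ therefore costs at most $e^{-rt+o(t)}$. The resulting function is $B_x$. \qed

\section{Distribution across scales}\label{s.spread}

For $\phi\in\cV^s(x)$ let $\|\phi\|_{x,\ell}$ be the maximum of $|\phi|$ on $\supp\mu^s_{x,\ell}$. These seminorms are nonincreasing in $\ell$, and
\begin{equation}\label{eq.equiv}
\|\phi\circ f^\ell\|_{x_{-\ell},j}=\|\phi\|_{x,\ell+j}.
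\end{equation}
Let $\overline\cV{}^s(x)$ be the quotient of $\cV^s(x)$ by the kernel of $\|\cdot\|_{x,0}$. It is a finite-dimensional normed space of continuous functions on $\supp\mu^s_{x,0}$.

\begin{lemma}\label{l.zeros}
For almost every $x$, every nonzero $\phi\in\overline\cV{}^s(x)$ satisfies $\mu^s_{x,0}(\phi=0)=0$.
\end{lemma}

\begin{proof}
By \eqref{eq.equiv}, $\dim\overline\cV{}^s(x_{-1})\le\dim\overline\cV{}^s(x)$. So this dimension is almost everywhere constant. It follows that, for almost every $x$, all the seminorms $\|\cdot\|_{x,\ell}$ have the same kernel.

The function $\phi\mapsto\mu^s_{x,0}(\phi\ne0)$ is positive and lower semicontinuous on the unit sphere of $\overline\cV{}^s(x)$. It therefore has a positive minimum $\beta(x)$.

Suppose that $Z=\{\phi=0\}$ has positive $\mu^s_{x,0}$-measure. For $\mu^s_{x,0}$-almost every $y\in Z$, the martingale theorem gives $\mu^s_{y,\ell}(Z)\to1$. By recurrence, $\limsup_\ell\beta(y_{-\ell})>0$. Hence $\mu^s_{y,\ell}(\phi\ne0)<\beta(y_{-\ell})$ for some $\ell$. Since $\cV^s(y)=\cV^s(x)$, the definition of $\beta$ forces $\|\phi\|_{y,\ell}=0$. Therefore $\|\phi\|_{x,0}=\|\phi\|_{y,0}=0$.
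\end{proof}

\begin{lemma}\label{l.uniform}
For every $\eta>0$ there are an integer $q\ge1$ and a set $\cQ$ with $\mu(\cQ)>1-\eta$ such that, for $x\in\cQ$ and $\phi\in\cV^s(x)$:
\begin{enumerate}
\item $\mu^s_{x,0}\big(|\phi|<e^{-q}\|\phi\|_{x,0}\big)\le\eta$;
\item if $\phi(x)=0$, then $\|\phi\|_{x,q}\le e^{-1}\|\phi\|_{x,0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to show that, for almost every $x$, both properties hold for all large $q$. If (i) failed for infinitely many $q$, compactness of the unit sphere would give a unit vector vanishing on a set of measure at least $\eta$. This contradicts Lemma \ref{l.zeros}. For (ii), the unit ball of $\overline\cV{}^s(x)$ is equicontinuous, $x\in\supp\mu^s_{x,0}$, and the diameter of $\xi_q(x)$ tends to $0$.
\end{proof}

The next statement says that the values of $-\log|\phi|$ cannot concentrate on a sparse set as the scale varies.

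\begin{prop}\label{p.spread}
Let $\eta,q,\cQ$ be as above. For almost every $x$ the following holds. Let $\phi\in\cV^s(x)$ with $\phi(x)=0$, let $I\subset\mathbb N$ be finite, and let $\mathcal B\subset\RR$ be a union of $b$ intervals of length at most $T$. Then
\[
\sum_{\ell\in I}\mu^s_{x,\ell}(-\log|\phi|\in\mathcal B)\le\#\{\ell\in I:x_{-\ell}\notin\cQ\}+\eta\,\#I+b\,q(T+q+1).
\]
\end{prop}

\begin{proof}
Put $a_\ell=-\log\|\phi\|_{x,\ell}$, a nondecreasing sequence. Terms with $a_\ell=\infty$ contribute nothing. Suppose that $x_{-\ell}\in\cQ$. By \eqref{eq.equiv} and Lemma \ref{l.uniform}, we have $-\log|\phi|\in[a_\ell,a_\ell+q]$ with $\mu^s_{x,\ell}$-probability at least $1-\eta$, and $a_{\ell+q}\ge a_\ell+1$. By the latter inequality, a given interval of length $T$ meets $[a_\ell,a_\ell+q]$ for at most $q(T+q+1)$ such indices $\ell$. Summing gives the bound.
\end{proof}

\section{The drift: Proof of Theorem \ref{teo.tech}}\label{s.drift}

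\subsection{Growth of the gap}
Let $d(y,z)$ be small. Apply \S\ref{ss.gap} in the chart centered at $z$. We get a point $v\in W^s_1(z)$ and a point of $W^u_1(y)$, both within $Cd(y,z)$ of $z$, which differ by a vertical vector of length $\asymp\Delta(y,z)$. Sliding the second point along its unstable leaf gives
\[
p^0=\exp_v\zeta_0\in W^u_1(y),\qquad\zeta_0\in E^s(v)\oplus E^c(v),\qquad|\zeta_0^s|\le|\zeta_0^c|\asymp\Delta(y,z).
\]

Suppose that $p^i=\exp_{v_i}\zeta_i$ has been defined, with $\zeta_i\in E^s\oplus E^c$ small. Then $\exp_{v_{i+1}}^{-1}f(p^i)=Df\,\zeta_i+O(|\zeta_i|^{1+\theta})$. Sliding $f(p^i)$ along its unstable leaf by a distance $O(|\zeta_i|^{1+\theta})$, we reach a point $p^{i+1}=\exp_{v_{i+1}}\zeta_{i+1}$ with
\[
\zeta_{i+1}\in E^s\oplus E^c,\qquad\zeta_{i+1}=Df\,\zeta_i+O(|\zeta_i|^{1+\theta}).
\]
By domination the inequality $|\zeta^s_i|\le|\zeta^c_i|$ persists, and $|\zeta^c_{i+1}|=\lambda^c(v_i)|\zeta^c_i|(1+O(|\zeta_i|^\theta))$. Also $S_n(v)=S_n(z)+O(1)$. So there is $\eps_0>0$ such that
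\begin{equation}\label{eq.growth}
\sum_{i<n}|\zeta_i|^\theta\le\eps_0\quad\Longrightarrow\quad|\zeta^s_n|\le|\zeta^c_n|\asymp e^{S_n(z)}\Delta(y,z).
\end{equation}

\begin{lemma}\label{l.scaling}
There is $\eps_1>0$ such that, if $\sum_{i=0}^nd(y_i,z_i)^\theta\le\eps_1$, then
\[
\Delta(y_n,z_n)\asymp e^{S_n(z)}\Delta(y,z).
\]
\end{lemma}

\begin{proof}
By induction on $i$, we have $p^i\in W^u_1(y_i)$ and
\[
|\zeta_i|\le Cd(v_i,y_i)\le C\big(d(y_i,z_i)+\lambda^id(y,z)\big).
\]
So \eqref{eq.growth} applies. Finally $\Delta(y_n,z_n)=\Delta(p^n,v_n)\asymp|\zeta_n|$ by (G3).
\end{proof}

\begin{lemma}\label{l.matching}
There are $C_1\ge1$ and $\kappa>0$ such that, for every $H\ge0$, the following holds for all sufficiently small $\delta>0$. Let $d(y,z)\le\delta^2$, and let $n$ be the first integer $n\ge0$ with $e^{S_n(z)}\Delta(y,z)\ge\delta$. Assume that $n$ exists and that
\[
S_n(z)-S_i(z)\ge(n-i)\chi^c/2-H\qquad(0\le i\le n).
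\]
Then there is a disc $\cD\subset W^u_1(y)$, with $f^n(\cD)$ a ball of radius $\delta/C_1$ in its leaf, such that every $w\in\cD$ satisfies:
\begin{enumerate}
\item $d(z_i,w_i)\le C_1\lambda^id(y,z)+C_1\delta\min\{1,e^{H-\kappa(n-i)}\}$ for $0\le i\le n$; in particular $d(z_i,w_i)\le2C_1\delta$ and $\sum_{i\le n}d(z_i,w_i)^\theta\le\eps_1$;
\item $\Delta(z_n,w_n)\ge\delta/C_1$;
\item $C_1^{-1}\Delta(y,z)\le\Delta(z,w)\le C_1\Delta(y,z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Delta_i=e^{S_i(z)}\Delta(y,z)$. Then $\Delta_n\asymp\delta$, and
\[
\Delta_i\le C\delta\min\{1,e^{H-(n-i)\chi^c/2}\}\qquad(0\le i\le n).
\]
Thus $\sum_{i\le n}\Delta_i^\theta\le C(e^H\delta)^\theta$ is as small as we wish. Induction using \eqref{eq.growth} gives $|\zeta_i|\asymp\Delta_i$ for all $i\le n$, with constants independent of $H$ and $\delta$.

Let $\cD=f^{-n}(W^u_{\delta/C_1}(p^n))$. Since $f^{-1}$ contracts unstable leaves, for $w\in\cD$ the leaf distance from $w_i$ to $p^i$ is at most
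\[
\lambda^{n-i}\delta+C\sum_{j=i}^{n-1}\lambda^{j-i}\Delta_j.
\]
Moreover $d(p^i,z_i)\le C\Delta_i+C\lambda^id(y,z)$. This gives $\cD\subset W^u_1(y)$ and (i), for any fixed $\kappa<\min\{\chi^c/2,-\log\lambda\}$.

We have $|\zeta^s_n|\le|\zeta^c_n|\asymp\delta$, $d(v_n,z_n)\le C\delta^2$ and $d(w_n,p^n)\le\delta/C_1$. For $C_1$ large, $\exp_{z_n}^{-1}w_n$ therefore lies in the cone of (G3) and has length $\asymp\delta$. Hence $\Delta(z_n,w_n)\asymp\delta$, which gives (ii). By (i), $S_n(w)=S_n(z)+O(1)$, and Lemma \ref{l.scaling} applies to the pair $(z,w)$. So $\Delta(z,w)\asymp e^{-S_n(z)}\delta\asymp\Delta(y,z)$, which is (iii).
\end{proof}

\subsection{Bad triples are rare}
Fix $T\ge1$, large depending only on $f,\mu,r$. Its size is specified in the proof of Claim \ref{c.drift}. Let $K\subset M$ be compact and $0<\delta<1$.

A number $\sigma$ is a \emph{bad level} for a point $p$ if there is $n\ge0$ with $p_n\notin K$ and $|S_n(p)-\sigma|\le T$. A triple $(x,y,z)$ with $\Delta(y,z)>0$ is \emph{bad} if its level
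\[
\sigma(x,y,z)=\log\big(\delta/\Delta(y,z)\big)
\]
is bad for $x$ or for $z$.

\begin{lemma}\label{l.bad}
Let $0<A<r$, $\gamma>0$ and $\eta>0$. There is $C_\eta$, independent of $K$ and $\delta$, such that for $R\in\{1,2\}$
\[
\limsup_{t\to\infty}\PP^R_t\big(\Delta(y,z)\ge e^{-At}\text{ and }(x,y,z)\text{ is bad}\big)\le2\eta+C_\eta\,\mu(M\setminus K).
\]
\end{lemma}

\begin{proof}
Let $N=\lceil3rt/\chi^c\rceil$. The laws of $x$ and $z$ are at most $C\mu$. So, with probability tending to $1$, both $S_n(x)$ and $S_n(z)$ exceed $2rt$ for all $n\ge N$. The levels under consideration are at most $At$, so only times $n<N$ can make them bad.

Let $b(x,z)$ be the number of $n<N$ with $x_n\notin K$, plus the number of $n<N$ with $z_n\notin K$. Its expectation is at most $CN\mu(M\setminus K)$.

Put $\phi=B_x(\cdot,z)-B_x(x,z)\in\cV^s(x)$, and note that $g_x(x,z)=0$. By Proposition \ref{p.approx} and (G2), for $x$ in a set of measure tending to $1$,
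\[
\Delta(y,z)\ge e^{-At}\quad\Longrightarrow\quad|\phi(y)|\asymp\Delta(y,z).
\]

Now condition on a pair $(x,z)$ with these properties. The event in the lemma forces $-\log|\phi(y)|$ into a union of $b(x,z)$ intervals of length $2T+C$, which do not depend on $(\ell,y)$. Apply Proposition \ref{p.spread} with $I=I_t$, divide by $\#I_t$, and integrate over $(x,z)$. Since $N/\#I_t$ is bounded, the lemma follows.
\end{proof}

\subsection{End of the proof}
Assume that $\mu$ is not SRB. Shrink $\Omega$ so that Lemma \ref{l.affine} holds at each of its points. Choose a compact set $K\subset\Omega$, of measure as close to $1$ as we wish, and a constant $H$ such that:
\begin{itemize}
\item $p\mapsto\nu_p$ is continuous on $K$ for the vague topology;
\item $S_i(p_{-i})\ge i\chi^c/2-H$ for all $p\in K$ and $i\ge0$.
\end{itemize}
Then fix $\delta$ as in Lemma \ref{l.matching}, so small that $C_1\delta<1/100$.

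Consider triples with $y\in W^{s,\ell(t)}_1(x)$ and $z\in W^{u,m(t)}_1(x)$. For large $t$ they satisfy $d(y,z)\le\delta^2$. Call such a triple \emph{regular} if $S_i(x)$ and $S_i(z)$ tend to $+\infty$ and
\[
e^{S_i(z)}\Delta(y,z)<\delta\qquad\text{for }0\le i\le m(t).
\]
For typical $x$ we have $\Delta(y,z)\le e^{-t+o(t)}$. We also have $S_i(z)\le t\chi^c/\chi^u+o(t)$ for $i\le m(t)$. Since $\chi^c<\chi^u$, regular triples have $\PP^1_t$-probability tending to $1$.

Let $(x,y,z)$ be regular and not bad, with $\Delta(y,z)>0$, and let $\sigma$ be its level. Let $n=n(z)>m(t)$ be the first time with $S_n(z)\ge\sigma$. Then $S_n(z)=\sigma+O(1)$, so $z_n\in K$ if $T$ is large. Lemma \ref{l.matching} therefore provides a disc $\cD(z)$.

For $w\in\cD(z)$ and $i\le m(t)$,
\[
d(w_i,y_i)\le d(w_i,z_i)+d(z_i,x_i)+d(x_i,y_i)<3/2.
\]
By induction on $i$ the leaf distance stays below $2$, so $\cD(z)\subset W^{u,m(t)}_2(y)$. Since $z$ is close to $x$ on the same unstable leaf,
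\begin{equation}\label{eq.sym}
\Delta(x,w)=\Delta(z,w)\asymp\Delta(y,z).
\end{equation}

\begin{claim}\label{c.drift}
For all large $t$, if $(x,y,z)$ is as above and $w\in\cD(z)$, then $(y,x,w)$ is bad.
\end{claim}

\begin{proof}
Suppose there are counterexamples with $t\to\infty$. Let $n'$ be the first time with $S_{n'}(x)\ge\sigma$. By bounded distortion and \eqref{eq.sym}, each of the five numbers
\[
S_n(z),\quad S_n(w),\quad S_{n'}(x),\quad S_{n'}(y),\quad\sigma(y,x,w)
\]
equals $\sigma+O(1)$, with constants independent of $K$ and $\delta$. We take $T$ larger than twice these constants. As neither triple is bad, the four points $z_n,w_n,x_{n'},y_{n'}$ lie in $K$.

By Proposition \ref{p.transverse}(ii) and (iii),
\[
\nu_{z_n}\propto L_*\nu_{x_{n'}},\qquad\nu_{w_n}\propto L'_*\nu_{y_{n'}},
\]
where $L=Df^n\circ h_{x,z}\circ Df^{-n'}$ and $L'=Df^n\circ h_{y,w}\circ Df^{-n'}$ are linear maps of norm $\asymp1$.

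Pass to a subsequence along which the four points and the two maps converge. Since $d(x_{n'},y_{n'})\to0$, the limit points are $\bar z,\bar w,\bar x,\bar x\in K$. Continuity on $K$ gives
\[
\nu_{\bar z}\propto\bar L_*\nu_{\bar x},\qquad\nu_{\bar w}\propto\bar L'_*\nu_{\bar x},
\]
with $\bar L,\bar L'$ invertible.

We have $n\to\infty$ and $d(y,z)\to0$. So Lemma \ref{l.matching}(i) gives
\[
d(\bar z_{-i},\bar w_{-i})\le C_1\delta\min\{1,e^{H-\kappa i}\}\qquad(i\ge0).
\]
Hence $\bar w\in\cW^{cu}(\bar z)$. If $\bar w$ belonged to $\cW^u(\bar z)$, the same bound would place it in $W^u_1(\bar z)$. This is impossible, because $\Delta(\bar z,\bar w)\ge\delta/C_1$. Thus $\pi_{\bar z}(\bar w)\ne0$.

Let $\psi$ be the affine map of Proposition \ref{p.transverse}(iii), so that $\nu_{\bar z}\propto\psi_*\nu_{\bar w}$. The affine map $\psi\bar L'\bar L^{-1}$ preserves $\nu_{\bar z}$ up to a constant and sends $0$ to $\pi_{\bar z}(\bar w)\ne0$. This contradicts Lemma \ref{l.affine}.
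\end{proof}

It remains to compare volumes on the two unstable leaves. Fix $A<A'<r$, a large $t$, and $(\ell,x,y)$. Define:
\begin{itemize}
\item $Z$, the set of $z\in W^{u,m(t)}_1(x)$ such that $(x,y,z)$ is regular, not bad, and has $\Delta(y,z)\ge e^{-At}$;
\item $Z'$, the set of $w\in W^{u,m(t)}_2(y)$ such that $(y,x,w)$ is bad and has $\Delta(x,w)\ge e^{-A't}$.
\end{itemize}
By Claim \ref{c.drift} and \eqref{eq.sym}, $\cD(z)\subset Z'$ for every $z\in Z$.

Select pairwise disjoint discs as follows. For $n=1,2,\dots$ in turn, add a maximal family of discs $\cD(z)$ with $n(z)=n$ that keeps the collection disjoint. The collection is countable. Each $\cD(z)$ meets a selected disc $\cD(z^*)$ with $n^*=n(z^*)\le n(z)$. By Lemma \ref{l.matching}(i), $d(z_i,z^*_i)\le4C_1\delta$ for $i\le n^*$. Since $z$ and $z^*$ lie on the same local unstable leaf,
\[
z\in f^{-n^*}\big(W^u_{5C_1\delta}(z^*_{n^*})\big).
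\]
By Lemma \ref{l.matching}(i) and bounded distortion, both this set and $\cD(z^*)$ have volume $\asymp\delta^{\dim E^u}/\prod_{i<n^*}J^u(z^*_i)$. Summing over the selected discs gives $\vol Z\le C\vol Z'$, with $C$ independent of $K$ and $\delta$.

Bounded distortion also gives $\vol W^{u,m(t)}_1(x)\asymp\vol W^{u,m(t)}_2(y)$. Integrate over $(\ell,x,y)$ and use the symmetry of its law:
\begin{align*}
\PP^1_t(\Delta\ge e^{-At})\le{}&o(1)+\PP^1_t(\Delta\ge e^{-At},\text{ bad})\\
&+C\,\PP^2_t(\Delta\ge e^{-A't},\text{ bad}).
\end{align*}
By Lemma \ref{l.bad}, the upper limit of the left side is at most $C(\eta+C_\eta\,\mu(M\setminus K))$. Let $\mu(K)\to1$ and then $\eta\to0$. This proves Theorem \ref{teo.tech}. \qed

\section{Pointwise estimates: Proof of Theorem \ref{teo.main}}\label{s.pointwise}

Assume that $\mu$ is not SRB. Let $N_t(x)$ be the supremum of $|B_x|$ on $\supp\mu^s_{x,\ell(t)}\times W^{u,m(t)}_1(x)$. It is nonincreasing in $t$.

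\begin{lemma}\label{l.limit}
For almost every $x$, the limit of $\frac1t\log N_t(x)$ exists in $[-\infty,0]$.
\end{lemma}

\begin{proof}
Let $\overline\cV{}^u(x)$ be the space of restrictions of elements of $\cV^u(x)$ to $W^u_1(x)$, with the sup norm. As in Lemma \ref{l.zeros}, its dimension is almost everywhere constant. Composition with $f$ and with $f^{-1}$ gives linear cocycles of norm at most $1$,
\[
\mathsf S_x:\overline\cV{}^s(x)\to\overline\cV{}^s(x_{-1}),\qquad\mathsf U_x:\overline\cV{}^u(x)\to\overline\cV{}^u(x_1).
\]
Choose measurable Euclidean norms on these spaces that are equivalent to the given ones up to a constant depending only on the dimension. Then
\[
N_t(x)\asymp\big\|(\mathsf S_x^{\ell(t)}\otimes\mathsf U_x^{m(t)})B_x\big\|.
\]
By the subadditive ergodic theorem, applied to exterior powers, every singular value of $\mathsf S^n_x$ and of $\mathsf U^n_x$ has an exponential growth rate in $[-\infty,0]$. The singular values of a tensor product are products of singular values of the factors, so they too have growth rates. For integer $t$, the operators $\mathsf S_x^{\ell(t)}\otimes\mathsf U_x^{m(t)}$ are the successive products of a bounded sequence of matrices. Theorem \ref{teo.ruelle} gives the limit along the integers, and monotonicity gives it for real $t$.
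\end{proof}

\begin{proof}[Proof of Theorem \ref{teo.main}]
We first show that the limit in Lemma \ref{l.limit} is almost surely at most $-r$. Otherwise there are $0<A_0<r$ and a set $X$ of positive measure on which $N_t\ge e^{-A_0t}$ for all $t\ge t_0$. Choose $\gamma,A,A'$ with
\[
(1+\gamma)A_0<A<A'<r.
\]
Shrinking $X$ and increasing $t_0$, we may assume that the error in Proposition \ref{p.approx} is at most $e^{-A't}$ for $x\in X$ and $t\ge t_0$.

Take $q,\cQ$ from Lemma \ref{l.uniform} with $\eta=\mu(X)/4$. The unit ball of $\overline\cV{}^u(x)$ is equicontinuous. So there are $c>0$ and a set $\cQ'$ with $\mu(\cQ')>1-\eta$ such that, for $x\in\cQ'$, every $\phi\in\overline\cV{}^u(x)$ satisfies $|\phi|\ge\frac12\sup|\phi|$ on a subset of $W^u_1(x)$ of volume at least $c$.

Let $\ell\in I_t$. The set of $x\in X$ with $x_{-\ell}\in\cQ$ and $x_{m(t)}\in\cQ'$ has measure at least $\mu(X)/2$. Fix such an $x$. Let $N$ be the supremum of $|B_x|$ on $\supp\mu^s_{x,\ell}\times W^{u,m(t)}_1(x)$, so that
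\[
N\ge N_{(1+\gamma)t}(x)\ge e^{-(1+\gamma)A_0t}.
\]
Choose $y^*\in\supp\mu^s_{x,\ell}$ with $\sup_z|B_x(y^*,z)|=N$. By the choice of $\cQ'$ and bounded distortion, $|B_x(y^*,z)|\ge N/2$ for a proportion at least $c/C$ of the points $z$. For each such $z$, Lemma \ref{l.uniform}(i) gives $|B_x(y,z)|\ge e^{-q}N/2$ with $\mu^s_{x,\ell}$-probability at least $1/2$. For these pairs and large $t$, (G2) gives $\Delta(y,z)\ge e^{-At}$. Hence
\[
\liminf_{t\to\infty}\PP^1_t(\Delta\ge e^{-At})>0,
\]
contradicting Theorem \ref{teo.tech}.

So $N_t(x)\le e^{-rt+o(t)}$ almost surely. By Proposition \ref{p.approx} and (G2),
\begin{equation}\label{eq.atoms}
\Delta\le e^{-rt+o(t)}\quad\text{on }\supp\mu^s_{x,\ell(t)}\times W^{u,m(t)}_1(x).
\end{equation}
Finally, for some $j$ the set of $p$ with $W^{s,j}_1(p)\subset\xi(p)$ has positive measure. The visits of the backward orbit of $x$ to this set have gaps of length $o(\ell)$ up to time $\ell$. Hence $W^{s,\ell}_1(x)\subset\xi_{\ell'}(x)$ for some $\ell'=\ell-o(\ell)$. Since $W^{s,\ell}_1(x)$ is open in its leaf,
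\[
\supp\mu^s_x\cap W^{s,\ell}_1(x)\subset\supp\mu^s_{x,\ell'}.
\]
Applying \eqref{eq.atoms} at time $t-o(t)$ gives the estimate of Definition \ref{def.JI}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.main}]
Suppose that $\mu$ is jointly integrable up to a finite order $r$. Let $\ell,m\ge0$, $y\in\supp\mu^s_x\cap W^{s,\ell}_\rho(x)$ and $z\in W^{u,m}_\rho(x)$. Put
\[
n=\ell+m,\qquad t=\frac{n\chi^s\chi^u}{\chi^s+\chi^u},\qquad j=\frac t{\chi^s}-\ell=m-\frac t{\chi^u}.
\]
We claim that, for $\rho$ small and almost every $x$,
\begin{equation}\label{eq.twoscales}
\Delta(y,z)\le\exp\big(-rt-j\chi^c+o(n)\big)\qquad\text{as }n\to\infty.
\end{equation}

Fix $A<r$. On a set $X$ of positive measure, $\sup_{\square_{t'}}\Delta\le e^{-At'}$ for all $t'\ge t_0$. By the ergodic theorem there is an integer $i=j+o(n)$ in $[-\ell,m]$ with $x_i\in X$. Then $(y_i,z_i)\in\square_{t-o(n)}(x_i)$.

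For $-\ell\le i'\le m$ we have $d(y_{i'},z_{i'})\le\rho(\lambda^{\ell+i'}+\lambda^{m-i'})$. So, for $\rho$ small, Lemma \ref{l.scaling} applies between the times $0$ and $i$. It gives
\[
\Delta(y,z)\le e^{-i\chi^c+o(n)}\Delta(y_i,z_i).
\]
Letting $A\to r$ proves \eqref{eq.twoscales}.

If $y=x$ or $z=x$, the gap is zero. Otherwise, for (i), take $\ell$ and $m$ maximal. Then $d(x,y)\,d(x,z)\ge C^{-(n+1)}$. Since \eqref{eq.twoscales} holds for every finite $r$, (i) follows.

For (ii), take $\ell=0$ and $m$ maximal. As $E^u$ is one-dimensional, $d(x,z)=e^{-m\chi^u+o(m)}$. On the other hand
\[
rt+j\chi^c=m\chi^u\,\frac{r\chi^s+\chi^c}{\chi^s+\chi^u}.
\]
This gives the estimate. The entropy of a $uu$-state is at least $\chi^u$ \cite{LY}. By Ruelle's inequality for $f^{-1}$ it is at most $\chi^s$. Therefore $\chi^u\le\chi^s$, and the last fraction exceeds $r/2$.
\end{proof}

\appendix

\section{Two statements about cocycles}

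We record the two forms of the multiplicative ergodic theorem used above. The first is the semi-invertible Oseledets theorem of Froyland, Lloyd and Quas \cite{FLQ}, with the tempered estimates of Dragi\v cevi\'c and Froyland \cite{DF}. The space $\mathcal S_x$ is the sum of the Oseledets spaces with exponent larger than $-\beta$.

\begin{teo}\label{teo.oseledets}
Let $L_x$ be a bounded measurable family of $N\times N$ matrices, not necessarily invertible, over an invertible ergodic system. Write $L^n_x=L_{x_{n-1}}\cdots L_x$, and let $\beta\in\RR$. There are $\kappa>0$ and measurable projections $\Pi_x$, with images $\mathcal S_x$, such that $L_x\Pi_x=\Pi_{x_1}L_x$ and $L_x:\mathcal S_x\to\mathcal S_{x_1}$ is bijective. Moreover, for every $\eps>0$ there is an $\eps$-tempered function $C_\eps$ such that, almost everywhere and for all $n\ge0$,
\begin{align*}
\|L^n_x(1-\Pi_x)\|&\le C_\eps(x)e^{-(\beta-\eps)n},\\
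\|(L^n_x|_{\mathcal S_x})^{-1}\Pi_{x_n}\|&\le C_\eps(x)e^{(\beta-\kappa)n}.
\end{align*}
\end{teo}

The second is deterministic \cite[Proposition 1.3]{Ru}.

\begin{teo}\label{teo.ruelle}
Let $(T_n)$ be a bounded sequence of $N\times N$ matrices and $T^n=T_n\cdots T_1$. Suppose that $\frac1n\log\|\wedge^qT^n\|$ converges in $[-\infty,\infty)$ for each $1\le q\le N$. Then $\frac1n\log\|T^nv\|$ converges in $[-\infty,\infty)$ for every vector $v$.
\end{teo}

\begin{thebibliography}{BEFRH}

\bibitem[ALOS]{ALOS} S. Alvarez, M. Leguil, D. Obata, B. Santiago, \emph{Rigidity of U-Gibbs measures near conservative Anosov diffeomorphisms on $\mathbb T^3$}, J. Eur. Math. Soc. 28 (2026), 2659--2750.

\bibitem[BP]{BP} L. Barreira, Y. Pesin, \emph{Nonuniform hyperbolicity}, Cambridge University Press, 2007.

\bibitem[BQ]{BQ} Y. Benoist, J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011).

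\bibitem[BDV]{BDV} C. Bonatti, L. D\'iaz, M. Viana, \emph{Dynamics beyond uniform hyperbolicity}, Springer, 2005.

\bibitem[BEFRH]{BEFRH} A. Brown, A. Eskin, S. Filip, F. Rodriguez Hertz, \emph{Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method}, arXiv:2502.14042.

\bibitem[BRH]{BRH} A. Brown, F. Rodriguez Hertz, \emph{Measure rigidity for random dynamics on surfaces and related skew products}, J. Amer. Math. Soc. 30 (2017).

\bibitem[DF]{DF} D. Dragi\v cevi\'c, G. Froyland, \emph{H\"older continuity of Oseledets splittings for semi-invertible operator cocycles}, Ergodic Theory Dynam. Systems 38 (2018); arXiv:1603.01421.

\bibitem[EM]{EM} A. Eskin, M. Mirzakhani, \emph{Invariant and stationary measures for the $SL(2,\RR)$ action on moduli space}, Publ. Math. IH\'ES 127 (2018).

\bibitem[EPZ]{EPZ} A. Eskin, R. Potrie, Z. Zhang, \emph{Geometric properties of partially hyperbolic measures and applications to measure rigidity}, arXiv:2302.12981.

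\bibitem[FLQ]{FLQ} G. Froyland, S. Lloyd, A. Quas, \emph{Coherent structures and isolated spectrum for Perron--Frobenius cocycles}, Ergodic Theory Dynam. Systems 30 (2010), 729--756.

\bibitem[HPS]{HPS} M. Hirsch, C. Pugh, M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[KS]{KS} B. Kalinin, V. Sadovskaya, \emph{Normal forms for non-uniform contractions}, J. Mod. Dyn. 11 (2017).

\bibitem[Ka]{Katz} A. Katz, \emph{Measure rigidity of Anosov flows via the factorization method}, Geom. Funct. Anal. 33 (2023); arXiv:1910.14091.

\bibitem[LS]{LS} F. Ledrappier, J.-M. Strelcyn, \emph{A proof of the estimation from below in Pesin's entropy formula}, Ergodic Theory Dynam. Systems 2 (1982).

\bibitem[LY]{LY} F. Ledrappier, L.-S. Young, \emph{The metric entropy of diffeomorphisms, I and II}, Ann. of Math. 122 (1985).

\bibitem[LXZ]{LXZ} M. Leguil, D. Xu, J. Zhang, \emph{Extremal distributions of partially hyperbolic systems: the Lipschitz threshold}, arXiv:2604.01100.

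\bibitem[PSW]{PSW} C. Pugh, M. Shub, A. Wilkinson, \emph{H\"older foliations}, Duke Math. J. 86 (1997).

\bibitem[Ru]{Ru} D. Ruelle, \emph{Ergodic theory of differentiable dynamical systems}, Publ. Math. IH\'ES 50 (1979).

\end{thebibliography}

\end{document}
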